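\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bP{\mathbb{P}}
\def\bE{\mathbb{E}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\def\sa{\mathsf{a}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}

\title{Sharp dependence on the dimension in Green's function and Krylov--Safonov estimates with $L_d$ drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
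\maketitle

\begin{abstract}
We determine how the Krylov--Safonov theory for $a^{ij}D_{ij}u+b^iD_iu=0$ depends on the dimension $d$, when the ellipticity ratio $K>1$ and the $L_d$-norm of $b$ are fixed.
The best Harnack constant is $\exp(S^{d+o(d)})$. The best H\"older exponent, and the least mass that a Green's function can give to half of a ball, are $\exp(-S^{d+o(d)})$. Here
\[
S=\frac{K-1}{e\log K}\,K^{1/(K-1)}>1
\]
is Specht's constant in the reverse arithmetic-geometric mean inequality.
The doubly exponential loss in proofs based on the ABP estimate is therefore real. It already occurs for diagonal coefficients arbitrarily close to the identity.
The upper bounds use convex Monge--Amp\`ere barriers and a measure estimate with the exact exponential rate.
The examples come from a controlled diffusion that stores a sign in the digits of its coordinates and corrects errors on exponentially many scales.
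\end{abstract}

\section{Introduction}

Fix a number $K>1$, and let $d\ge2$. In the unit ball $B_1\subset\bR^d$ we consider the operators
\[
\cL u=a^{ij}D_{ij}u+b^iD_iu,
\]
where the symmetric matrix $a=[a^{ij}(x)]$ and the vector $b=(b^i(x))$ are restricted only by
\begin{equation}\label{eq_class}
|\xi|^2\le a^{ij}(x)\xi_i\xi_j\le K|\xi|^2,\qquad \|b\|_{L_d(B_1)}\le\|b\|,
\end{equation}
with a given number $\|b\|\ge0$. The regularity theory of such operators rests on three estimates:
\begin{align}
\int_E G(x,y)\,dy&\ge g &&\text{if } x\in B_{1/2},\ E\subset B_{1/2},\ |E|\ge\tfrac12|B_{1/2}|,\label{eq_green}\\
\sup_{B_{1/2}}u&\le H\inf_{B_{1/2}}u &&\text{if } \cL u=0 \text{ and } u\ge0 \text{ in } B_1,\label{eq_harnack}\\
\osc_{B_r}u&\le Cr^{\alpha}\osc_{B_1}u &&\text{if } \cL u=0 \text{ in } B_1,\ 0<r\le1.\label{eq_holder}
\end{align}
Here $G$ is the Green's function of $\cL$ in $B_1$, and the positive constants depend only on $d$, $K$, and $\|b\|$.
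The subject of this paper is the \emph{true size} of $g$, $H$, and $\alpha$ in high dimensions.

\medskip

Estimates \eqref{eq_harnack} and \eqref{eq_holder} are due to Krylov and Safonov \cite{KS,Saf80}, and lower bounds of the type \eqref{eq_green} to Evans \cite{Evans} and Fabes and Stroock \cite{FS}.
Drifts in $L_d$ were treated by Safonov \cite{Saf10} and Krylov \cite{Kry21}.
Jung and Woo \cite{JW} then showed that convex solutions of Monge--Amp\`ere equations give an analytic way to handle such drifts in the Fabes--Stroock theory.
All these works start from the Aleksandrov--Bakel'man--Pucci (ABP) estimate.

For \emph{upper} bounds on $G$, the optimal integrability exponent without drift is now known: Pucci's conjecture has been proved by Chen, Trudinger, and Wang \cite{CTW} and by Hung and Wu \cite{HW}.
Much less is known about \eqref{eq_green}--\eqref{eq_holder}.
The ABP estimate controls a supersolution on a fraction of the ball that is exponentially small in $d$. It must therefore be applied exponentially many times, and each application costs a factor.
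The resulting constants are doubly exponential.
For example, for $b=0$ the weak Harnack inequality of Mooney \cite{Moo} gives
\[
\log(1/\alpha)\le C(2dK)^{d-1}.
\]
Related bounds for the exponent in the $W^{2,\varepsilon}$ estimate were obtained by Le \cite{Le}, Mooney \cite{Moo}, and Nascimento and Teixeira \cite{NT22,NT26}.

Known examples are far from these bounds.
Safonov \cite{Saf87} showed that $\alpha\to0$ as $K\to\infty$ when $d\ge3$, which leaves open what happens for fixed $K$.
For the Laplacian one may take $\alpha=1$ and $H=3^d$.
Bass and Gordina \cite{BG} studied the failure of Harnack's inequality in infinite dimensions, and Peres and Wang \cite{PW} bounded the Harnack constant of $p$-harmonic functions by $\exp(C_pd\log d)$.
For divergence form equations, Guerra \cite{Gue} recently found the sharp dependence of the H\"older exponent on the ellipticity in a fixed dimension.
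We know of no earlier example in which one of the constants in \eqref{eq_green}--\eqref{eq_holder} is worse than singly exponential in $d$.
One could thus hope that the second exponential is an artifact of the ABP method.

We prove that it is not, and we find the exact rate. For every $K>1$ and every $\|b\|$, the optimal constants satisfy
\[
\log H=S^{d+o(d)},\qquad \log\frac1\alpha=S^{d+o(d)},\qquad \log\frac1g=S^{d+o(d)}
\]
as $d\to\infty$, where
\begin{equation}\label{eq_S}
S=S(K):=\frac{K-1}{e\log K}\,K^{1/(K-1)}>1 .
\end{equation}
This number is Specht's ratio \cite{Spe}, the supremum of the quotient of the arithmetic and the geometric mean of numbers in $[1,K]$.

\subsection{Contact sets and error correction}

The upper bounds follow the method of sliding paraboloids \cite{Cab,Sav}, in the global form introduced by Mooney \cite{Moo}.
The Jacobian of the map from contact points to vertices is at most $(\tr a/d)^d/\det a\le S^d$.
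The point is to lose no further factor of the form $C^d$.
We do this by increasing the opening so fast that the previous contact set has Jacobian at most about $1$.
The drift is absorbed by convex barriers with bounded gradient, an idea that we take from \cite{Kry21,JW}.

The main work is the construction of examples.
Consider a martingale $X_t$ in $\bR^d$ whose coordinates diffuse with speeds $a_i(t)\in[1,K]$ that we are free to choose.
We construct an \emph{odd} function $h$ and a choice of speeds for which $h(X_t)$ stays positive, except with a doubly exponentially small probability per unit of $\log t$.
The reflected process keeps $h$ negative.
Thus two diffusions starting close together can be told apart after traveling an enormous distance, and this forces $\alpha$ to be small.

If a coordinate is slowed down whenever its $k$-th digit in a large base lies in a prescribed set, then this digit becomes biased.
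When this is done for almost all coordinates, the process enters a set of relative measure about $S^{-d}$. We call this pattern a \emph{positive run} at scale $k$, and its reflection a \emph{negative run}.
The \emph{state} at a given scale is the sign of the last run at that scale or a coarser one, and $h$ is the average of the states over $N$ consecutive scales.
Whenever the state is not positive, or a negative run is about to form, the finer scales take over the speeds and create a positive run.
They move much faster, so they almost always succeed in time.
To spoil $h$, a positive proportion of the $N$ scales must fail together.

All scales compete for the same $d$ speeds, so corrections must be rare enough not to disturb the coarser scales.
A given scale needs a correction during a fraction of the time of about $S^{-d}$. Hence one can use nearly $N=S^d$ scales, which matches the upper bound.
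Coefficients oscillating on many scales were used for other purposes by Nadirashvili \cite{Nad} and by Le, Sun, and Tran \cite{LST}. Error correction by a hierarchy of scales is in the spirit of G\'acs \cite{Gacs}. No result of these three papers is needed here.

\medskip

Section \ref{sec_main} contains the definitions and the precise statements.
Section \ref{sec_aux} collects barriers and one-dimensional facts, and the theorems are proved in Section \ref{sec_proofs}.

\section*{Notation}

The Euclidean norm and the maximum norm of $x\in\bR^d$ are $|x|$ and $|x|_\infty$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.
For a set $E$, $|E|$ is its Lebesgue measure and $1_E$ is its indicator.
We write $B_r(x)$ for open balls and $B_r=B_r(0)$. Comparison with cubes gives
\begin{equation}\label{eq_vol}
2/\sqrt d\le|B_1|^{1/d}\le2 .
\end{equation}
The identity matrix is $\Id$, $c_+=\max\{c,0\}$, and $\osc_E u=\sup_Eu-\inf_Eu$.
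For a path $X$ in $\bR^d$, $\osc_{[s,t]}X$ is the diameter of $X([s,t])$ in the maximum norm.
The letters $c$ and $C$ stand for positive constants that may change from line to line. From Section \ref{sec_aux} on, they never depend on $d$.

\section{Preliminaries and main results}\label{sec_main}

We work with operators satisfying \eqref{eq_class} whose coefficients are smooth in $\overline{B_1}$. No estimate depends on their derivatives.
Solutions, subsolutions, and supersolutions in a ball $B$ belong to $C^2(B)\cap C(\overline B)$.
The Green's function is normalized so that $u(x)=\int_{B_1}G(x,y)F(y)\,dy$ solves $\cL u=-F$ in $B_1$ and vanishes on $\partial B_1$.
Conditions \eqref{eq_class} are preserved when a ball contained in $B_1$ is rescaled to $B_1$.

From now on, $g(d,K,\|b\|)$ and $H(d,K,\|b\|)$ are the best constants for which \eqref{eq_green} and \eqref{eq_harnack} hold for all these operators.
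We let $\alpha(d,K,\|b\|)$ be the supremum of the exponents in $(0,1]$ for which \eqref{eq_holder} holds with \emph{some} constant $C$ independent of $\cL$, $u$, and $r$. This constant may depend on $d$ in any way.

\begin{remark}[Measurable coefficients]
The values of $H$ and $\alpha$ do not change if one also admits measurable coefficients and solutions $u\in W^2_d(B_1)$.
Indeed, $b^iD_iu\in L_d(B_1)$ by the equation. Truncating $b$ and then mollifying $a$ and $b$, we obtain smooth operators $\cL_j$ satisfying \eqref{eq_class} with $\cL_ju\to0$ in $L_d(B_1)$.
By the ABP estimate \cite[Theorem 9.1]{GT}, the solutions of $\cL_ju_j=0$ with the boundary values of $u$ converge to $u$ uniformly.
\end{remark}

\begin{theorem}\label{thm_main}
Let $K>1$ and $\|b\|\ge0$, and let $S(K)$ be given by \eqref{eq_S}. Then the constants $H$, $\alpha$, and $g$ corresponding to $(d,K,\|b\|)$ satisfy
\[
\lim_{d\to\infty}(\log H)^{1/d}
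=\lim_{d\to\infty}\Big(\log\frac1\alpha\Big)^{1/d}
=\lim_{d\to\infty}\Big(\log\frac1g\Big)^{1/d}
=S(K).
\]
\end{theorem}

Theorem \ref{thm_main} follows from two more precise statements. The first one holds in every dimension and allows the drift to grow with $d$.

\begin{theorem}\label{thm_upper}
There is $C=C(K)$ such that, for all $d\ge2$ and $\|b\|\le\sqrt d/100$,
\[
\log\frac1g\le CS^d\log^2d,\qquad
\log\frac1\alpha\le CS^d\log^2d,\qquad
\log H\le CS^dd^2\log^2d .
\]
\end{theorem}

The second one gives the examples. They have neither a drift nor mixed derivatives.

\begin{theorem}\label{thm_lower}
Let $K>1$ and $1<s<S(K)$. For every sufficiently large $d$ there are $\beta\in(0,\exp(-s^d)]$ and $\varrho_0\ge1$ with the following property.
For each $\varrho>\varrho_0$ there are smooth functions $a_1,\dots,a_d\colon\overline{B_\varrho}\to[1,K]$ and $u\colon\overline{B_\varrho}\to\bR$ such that
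\[
\sum_{i=1}^da_i(x)D_{ii}u=0\quad\text{in } B_\varrho,\qquad
\sup_{B_\varrho}|u|\le2\varrho^\beta,\qquad
\osc_{B_{\varrho_0}}u\ge\frac1{20}.
\]
In particular, $\alpha(d,K,0)\le\exp(-s^d)$.
\end{theorem}

\begin{remark}
As $K\downarrow1$ we have $\log S(K)\sim(K-1)^2/8$. Thus $S^d$ is bounded when $K-1=O(d^{-1/2})$, which is the scale of the Cordes condition.
As $K\to\infty$ we have $S(K)\sim K/(e\log K)$.
Our examples require $d$ to be large in terms of $K$, so they say nothing about the limit $K\to\infty$ in a fixed dimension. We also do not determine the subexponential factor in front of $S^d$.
\end{remark}

\section{Auxiliary estimates}\label{sec_aux}

Let $L=(K-1)/\log K$ be the logarithmic mean of $1$ and $K$. Then $\sqrt K<L<(K+1)/2$ and
\begin{equation}\label{eq_logS}
\log S=\log L-1+\frac1L .
\end{equation}
In particular, $1<S<K$. The constant $S$ enters the upper bounds through the following inequality.

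\begin{lemma}[Specht \cite{Spe}]\label{lem_specht}
If $\Id\le a\le K\Id$, then $(\tr a/d)^d\le S^d\det a$.
\end{lemma}

\begin{proof}
By concavity, $\log\lambda\ge(\lambda-1)/L$ for $\lambda\in[1,K]$. With $m=\tr a/d$, this gives $\log m-d^{-1}\log\det a\le\log m-(m-1)/L$. The right-hand side is largest at $m=L$, where it equals $\log S$.
\end{proof}

The next lemma is a version of the convex barriers of Aleksandrov used in \cite{Kry21,JW}. We need its dependence on $d$.

\begin{lemma}\label{lem_convex}
Let $B$ be a ball of radius $\rho$, let $F\in C(\overline B)$ be nonnegative, and let $M>\|F\|_{L_d(B)}$.
There is a smooth convex function $z\le0$ on $\overline B$ such that $a^{ij}D_{ij}z\ge F$ for all $a\ge\Id$, and
\[
|z|\le\frac{2M\rho}{\sqrt d},\qquad |Dz|\le\frac{2M}{\sqrt d}.
\]
\end{lemma}

\begin{proof}
By scaling, we take $B=B_1$. Choose a smooth $\tilde F>0$ on $\overline{B_2}$ with $\tilde F\ge F$ in $B_1$ and $\|\tilde F\|_{L_d(B_2)}\le M$.
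By \cite[Theorem 1.1]{CNS}, the problem $\det D^2z=(\tilde F/d)^d$ in $B_2$, $z=0$ on $\partial B_2$, has a smooth convex solution.
We have $a^{ij}D_{ij}z\ge\Delta z\ge\tilde F$.
If $m=\max|z|$, then $Dz(B_2)\supset B_{m/4}$, so that $|B_1|(m/4)^d\le(M/d)^d$. By \eqref{eq_vol}, $m\le2M/\sqrt d$.
Finally, convexity gives $|Dz|\le m$ in $\overline{B_1}$.
\end{proof}

In the next two lemmas we assume that $\|b\|\le\sqrt d/100$.

\begin{lemma}\label{lem_chain}
There is a positive integer $\kappa\le CKd$, with an absolute constant $C$, such that the following holds.
If $u\ge0$ and $\cL u\le0$ in $B_1$, and $0<r\le(1-|y|)/2$, then
\[
\inf_{B_{1/2}}u\ge r^\kappa\inf_{B_r(y)}u .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq_double}
\inf_{B_{2\rho}(x)}u\ge e^{-12Kd}\inf_{B_\rho(x)}u\qquad\text{if } B_{3\rho}(x)\subset B_1 .
\end{equation}
Rescale $B_{3\rho}(x)$ to $B_3$. Lemma \ref{lem_convex} with $F=4|b|$ and $M=\sqrt d/20$ gives $z$ with $-1/2\le z\le0$ and $|Dz|\le1/2$.
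Set $\psi(x)=z(x)-|x|^2/2$. In $B_3\setminus B_1$ we have $1/2\le|D\psi|\le4$, and hence $\cL\psi\ge-Kd$.
With $\lambda=4Kd$, the function $w=e^{\lambda\psi}-e^{-9\lambda/2}$ therefore satisfies
\[
\cL w\ge\lambda e^{\lambda\psi}(-Kd+\lambda/4)=0\quad\text{in } B_3\setminus B_1 .
\]
Moreover, $w\le1$ on $\partial B_1$, $w\le0$ on $\partial B_3$, and $w\ge e^{-3\lambda}$ in $B_2$. Comparing $u$ with $w\inf_{B_1}u$, we get \eqref{eq_double}.

Now put $\rho(x)=(1-|x|)/3$. At most $C\log(1/r)$ applications of \eqref{eq_double} lead from $B_r(y)$ to $B_{\rho(y)}(y)$.
If $|x'-x|\le\frac34\rho(x)$, then $B_{\rho(x')}(x')\subset B_{2\rho(x)}(x)$, and a full step of this length toward the origin multiplies $\rho$ by $5/4$.
Thus at most $C\log(1/r)$ further applications lead to $B_{1/3}$, and one more leads to $B_{2/3}$.
\end{proof}

\begin{lemma}\label{lem_small}
Let $j\ge1$ be an integer and $B=B_\rho(y)\subset B_1$. Suppose that $\cL v\ge0$ and $v\le1$ in $B$, and that
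\[
|\{v\ge0\}\cap B|\le(40Kj\sqrt d)^{-d}|B| .
\]
Then $v(y)\le2^{-j}$.
\end{lemma}

\begin{proof}
Let first $j=1$ and $B=B_1$. By \eqref{eq_vol}, the upper semicontinuous function $2Kd\,1_{\{v\ge0\}}+3|b|$ has $L_d$-norm at most $\sqrt d/10+3\sqrt d/100$.
It therefore has a continuous majorant $F$ of norm less than $M=\sqrt d/4$.
Take $z$ from Lemma \ref{lem_convex}, so that $|z|\le1/2$ and $|Dz|\le1/2$, and put $w=|x|^2-z$.
Then $\cL w\le2Kd+3|b|-F\le0$ in $\{v>0\}$, and $w\ge v$ on the boundary of this set. Hence $v(0)\le w(0)\le1/2$.

For general $j$, every ball of radius $\rho/j$ in $B$ satisfies the measure condition with $j=1$. By the first case, the maximum of $v_+$ on $\{|x-y|\le(i-1)\rho/j\}$ is at most half of its maximum on $\{|x-y|\le i\rho/j\}$, for $i=1,\dots,j$.
\end{proof}

We turn to the tools for Theorem \ref{thm_lower}. In the next lemma $S$ appears for the second time, now as a large deviation rate.
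For a smooth positive $1$-periodic function $\sa$, we denote by $e^{t\sa D^2}$ the semigroup generated by $\sa(y)\,d^2/dy^2$ on $1$-periodic functions.

\begin{lemma}\label{lem_profile}
Let $0<I<\log S$. There are a smooth $1$-periodic function $f\colon\bR\to[0,1]$, numbers $\theta>1/2$ and $\gamma>0$, and an integer $T\ge1$ such that $f(0)=0$, $f(y)+f(-y)\le1$, and, with $\sa:=K-(K-1)f$,
\begin{align}
e^{T\sa D^2}f&\ge\theta+3\gamma,\label{eq_prof1}\\
K^{-(\theta-\gamma)}\,e^{tD^2}(K^f)&\le e^{-I-2\gamma}\qquad\text{for all } t\ge T.\label{eq_prof2}
\end{align}
\end{lemma}

\begin{proof}
The invariant density of $\sa D^2$ on the circle is proportional to $1/\sa$. Hence, as $t\to\infty$, we have uniformly
\[
e^{t\sa D^2}f\to\frac{\int_0^1f/\sa}{\int_0^11/\sa},\qquad e^{tD^2}(K^f)\to\int_0^1K^f .
\]
Put $\theta_*=(K-L)/(K-1)$ and $\nu=\theta_*/L$, so that $1+(K-1)\nu=K/L$.
Since $L<(K+1)/2$ and $K/L<\sqrt K<(K+1)/2$, we have $\theta_*>1/2$ and $\nu<1/2$.
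For the indicator of $(0,\nu)$ in place of $f$, the two limits above become
\[
\frac{K\nu}{1+(K-1)\nu}=\theta_*\qquad\text{and}\qquad\frac KL=\frac{K^{\theta_*}}S .
\]
The last equality follows from \eqref{eq_logS} and $(1-\theta_*)\log K=1-1/L$.
Choose $\gamma>0$ so small that $\theta:=\theta_*-4\gamma>1/2$ and $K^{5\gamma}/S<e^{-I-2\gamma}$.
Then take a smooth $f$ with values in $[0,1]$, supported in $(0,\nu)+\bZ$ and sufficiently close to the indicator in $L_1(0,1)$. Finally take $T$ large.
\end{proof}

We also use two standard martingale inequalities.
If $M$ is a continuous martingale with $M_0=0$ and $\langle M\rangle_t\le V$, then $\bP(\sup_{s\le t}M_s\ge\lambda)\le e^{-\lambda^2/(2V)}$; see \cite[Chapter IV]{RY}.
Consequently, a continuous $(\cF_t)$-martingale $X$ in $\bR^d$ with $d\langle X_i\rangle_t\le2K\,dt$ for each $i$ satisfies
\begin{equation}\label{eq_tail}
\bP\Big(\osc_{[s,s+\tau]}X>\rho\,\Big|\,\cF_s\Big)\le2d\exp\Big(-\frac{\rho^2}{16K\tau}\Big).
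\end{equation}
Next, let $\xi_1,\dots,\xi_m\in[0,1]$ be an adapted sequence, and suppose that the conditional mean of each term given the past is at most $\eta$. Then the Azuma--Hoeffding inequality gives
\begin{equation}\label{eq_azuma}
\bP(\xi_1+\dots+\xi_m>2\eta m)\le e^{-\eta^2m/2}.
\end{equation}

\section{Proofs of the main results}\label{sec_proofs}

Theorem \ref{thm_upper} is proved in Section \ref{sec_upper}.
The controlled diffusion is defined in Section \ref{sec_control} and analyzed in Section \ref{sec_key}. The outcome is Proposition \ref{prop_stop}, which we convert into solutions of elliptic equations in Section \ref{sec_final}.

\subsection{Measure estimate and proof of Theorem \ref{thm_upper}}\label{sec_upper}

In this subsection $\|b\|\le\sqrt d/100$ and $C=C(K)$.

\begin{proposition}\label{prop_measure}
Let $u\ge0$ and $\cL u\le0$ in $B_1$, and let $\mu\in(0,1/2]$. There is a Borel set $\Gamma\subset B_{1/2}$ with $|B_{1/2}\setminus\Gamma|\le\mu|B_{1/2}|$ such that
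\[
u+|\cL u|\le\exp\big(CS^d\log^2(d/\mu)\big)\inf_{B_{1/2}}u\qquad\text{on }\Gamma .
\]
\end{proposition}

\begin{proof}
By the strong maximum principle, we may assume that $\inf_{B_{1/2}}u=1$. Put $r=\mu/(16Kd)$ and $t_0=2r^{-\kappa-2}$. For $t\ge t_0$, consider the compact sets
\[
\Gamma_t=\big\{x:\ |x|\le\tfrac12+2r,\ u(x)\le t,\ |Du(x)|\le2rt,\ D^2u(x)\ge-t\Id\big\},
\]
which increase with $t$.
Let $y\in B_{1/2}$. By Lemma \ref{lem_chain}, $\inf_{B_r(y)}u\le r^{-\kappa}$, so the minimum of $u(x)+\frac t2|x-y|^2$ over $\overline{B_1}$ is at most $tr^2$.
A minimum point $x$ thus satisfies $|x-y|\le2r$, $y=x+Du(x)/t$, and $x\in\Gamma_t$. The area formula gives
\begin{equation}\label{eq_area}
|B_{1/2}|\le\int_{\Gamma_t}\cJ_t\,dx,\qquad\cJ_t:=\det(\Id+D^2u/t).
\end{equation}

On $\Gamma_t$ we have $a^{ij}D_{ij}u\le2rt|b|$. The arithmetic-geometric mean inequality, the bound $\tr a\ge d$, and Lemma \ref{lem_specht} yield
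\[
\cJ_t\le\frac1{\det a}\Big(\frac{\tr a+2r|b|}d\Big)^d\le S^d\Big(1+\frac{2r|b|}d\Big)^d\quad\text{on }\Gamma_t .
\]
Let $U=\{2r|b|>1\}$. Then $\cJ_t\le eS^d$ on $\Gamma_t\setminus U$. Also, by $S<K$ and \eqref{eq_vol},
\[
\int_{\Gamma_t\cap U}\cJ_t\,dx\le(4rK\|b\|)^d\le\Big(\frac\mu{400\sqrt d}\Big)^d\le\frac\mu8|B_{1/2}| .
\]
There is a much better bound on an earlier set. Let $s\ge t_0$ and $t=s/r$. On $\Gamma_s\setminus U$,
\[
\Delta u+ds\le\tr\big(a(D^2u+s\Id)\big)\le s+Kds .
\]
Hence $\Delta u\le Kds$ there, and $\cJ_t\le e^{\Delta u/t}\le e^{\mu/16}\le1+\mu/8$.

Set $m_t=|\Gamma_t\setminus U|/|B_{1/2}|$. Inserting the three bounds into \eqref{eq_area}, we obtain
\[
1\le\frac\mu8+\Big(1+\frac\mu8\Big)m_s+eS^d(m_{s/r}-m_s).
\]
If $m_s\le1-\mu/2$, this implies $eS^d(m_{s/r}-m_s)\ge1-m_s-\mu/4\ge(1-m_s)/2$, that is,
\[
1-m_{s/r}\le\Big(1-\frac1{2eS^d}\Big)(1-m_s).
\]
It follows that $m_t>1-\mu/2$ for some $t=t_0r^{-j}$ with $0\le j\le1+2eS^d\log(2/\mu)$.

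Let $\Gamma=(\Gamma_t\setminus U)\cap B_{1/2}$. Since $(1+4r)^d-1\le\mu/2$, we have $|\Gamma|\ge(1-\mu)|B_{1/2}|$.
On $\Gamma$ we have $u\le t$ and $0\ge\cL u\ge-(Kd+1)t$.
Finally, $\kappa\le Cd\le CS^d$, so that $\log t\le CS^d\log^2(d/\mu)$.
\end{proof}

Iteration over dyadic balls gives the following implication, for $\varepsilon\in(0,1)$:
\begin{equation}\label{eq_osc}
\osc_{B_{1/2}}u\le(1-\varepsilon)\osc_{B_1}u\ \text{ for all $\cL$ and all solutions $u$}\quad\Longrightarrow\quad\alpha\ge\varepsilon .
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_upper}}]
Take $\mu=1/4$ in Proposition \ref{prop_measure}. It shows that, with $\varepsilon=\frac12\exp(-CS^d\log^2(4d))$, a nonnegative supersolution satisfies $u\ge\varepsilon$ in $B_{1/2}$ as soon as $u+|\cL u|\ge1/2$ on more than a quarter of $B_{1/2}$.

Let $E$ be as in \eqref{eq_green}, and choose smooth $0\le F_j\le1$ converging to $1_E$ almost everywhere.
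For large $j$, the observation applies to $\int G(\cdot,y)F_j(y)\,dy$. Hence $g\ge\varepsilon$.
If $0\le u\le1$ is a solution, the observation applies to $u$ or to $1-u$. Hence $\alpha\ge\varepsilon$ by \eqref{eq_osc}.

For Harnack's inequality we use the classical argument of \cite{KS,Saf80}.
Let $u$ be a positive solution, let $x_0$ maximize $(1-|x|)^\kappa u(x)$, and put $r=(1-|x_0|)/2$.
The function $v=2^{-\kappa}(u/u(x_0)-1/2)$ satisfies $v\le1$ in $B_r(x_0)$ and $v(x_0)>2^{-\kappa-2}$. By Lemma \ref{lem_small},
\[
|\{u\ge u(x_0)/2\}\cap B_r(x_0)|>\mu|B_r|,\qquad\mu:=\big(40K(\kappa+2)\sqrt d\big)^{-d}.
\]
We have $\log(d/\mu)\le Cd\log d$. Proposition \ref{prop_measure}, applied in $B_{2r}(x_0)$, now gives $u(x_0)\le M\inf_{B_r(x_0)}u$ with $M=\exp(CS^dd^2\log^2d)$.
By the choice of $x_0$ and Lemma \ref{lem_chain},
\[
\sup_{B_{1/2}}u\le4^\kappa r^\kappa u(x_0)\le4^\kappa M\inf_{B_{1/2}}u .\qedhere
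\]
\end{proof}

\subsection{Construction of a controlled diffusion}\label{sec_control}

Fix $I\in(0,\log S)$ and an integer $\ell\ge3$, and take $f,\sa,\theta,\gamma,T$ from Lemma \ref{lem_profile}. Put $J=\ell+2$ and write
\[
d=Jn+d',\qquad 100\le d'<100+J .
\]
In Sections \ref{sec_control} and \ref{sec_key}, the constants $c$ and $C$ depend only on $K$, $I$, and $\ell$, and \emph{$n$ is assumed to be large in terms of these three quantities}. We set
\[
R=n^2,\qquad N=\lceil e^{I(\ell-2)n}\rceil .
\]

\noindent\emph{Levels, runs, and states.}
Split the first $Jn$ coordinates into blocks $\cB_0,\dots,\cB_{J-1}$ of size $n$. The other $d'$ coordinates are called \emph{free}.
A \emph{level} is an integer $k\in\bZ$. It corresponds to the length scale $R^{-k}$ and to the block $\cB_k:=\cB_{k\bmod J}$. Define
\[
Z_k(x)=\frac1n\sum_{i\in\cB_k}f(R^kx_i),\qquad
\omega_k(x)=\begin{cases}1&\text{if } Z_k(x)>\theta,\\-1&\text{if } Z_k(-x)>\theta,\\0&\text{otherwise.}\end{cases}
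\]
The first two cases exclude each other, because $Z_k(x)+Z_k(-x)\le1<2\theta$.

A \emph{run} of $x$ is a sequence of $\ell$ consecutive levels on which $\omega_k(x)$ has the same nonzero value, called the sign of the run.
The \emph{state} $\Sigma_k(x)$ is the sign of the last run that ends at or before level $k$. If there is no such run, we put $\Sigma_k(x)=0$.
Note that $\omega_k$ and $\Sigma_k$ are odd Borel functions. The \emph{alarm set} of level $k$ is
\[
A_k=\{x:\ \Sigma_k(x)\ne1\}\cup\{x:\ \omega_{k-\ell+2}(x)=\dots=\omega_k(x)=-1\}.
\]
The second set consists of the points that are one level short of a negative run ending at $k+1$.

\begin{lemma}\label{lem_comb}
\begin{enumerate}
\item[(1)] If $x\in A_k\setminus A_{k-1}$, then $\omega_{k-\ell+2}(x)=\dots=\omega_k(x)=-1$.
\item[(2)] Suppose that for each $i\in\{k-\ell+1,\dots,k\}$ we have $x\notin A_{i-1}$ or $\omega_i(x)=1$. Then $\Sigma_k(x)=1$.
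\end{enumerate}
\end{lemma}

\begin{proof}
If $x\notin A_{i-1}$, then $\Sigma_{i-1}(x)=1$ and no negative run ends at $i$, so $\Sigma_i(x)=1$. This gives (1).
In the situation of (2), it also shows that $\Sigma_{i-1}(x)=1$ implies $\Sigma_i(x)=1$ for each of the $\ell$ levels $i$.
Thus, if $\Sigma_k(x)\ne1$, then $\Sigma_{i-1}(x)\ne1$, and hence $\omega_i(x)=1$, for all of them. But then a positive run ends at $k$, a contradiction.
\end{proof}

\noindent\emph{The control.}
Each level has a margin $\rho_k$, a time step $\tau_k$, and a delayed sampling time $\pi_k(t)$:
\[
\rho_k=\frac{\gamma R^{-k}}{2\sup|f'|},\qquad\tau_k=R^{-2k-1},\qquad\pi_k(t)=(\lfloor t/\tau_k\rfloor-1)\tau_k\in(t-2\tau_k,t-\tau_k].
\]
We have $\rho_k^2/\tau_k=cR$, and
\begin{equation}\label{eq_lip}
|x-y|_\infty\le2\rho_k\quad\Longrightarrow\quad|Z_k(x)-Z_k(y)|\le\gamma .
\end{equation}

Let $w$ be a $d$-dimensional Wiener process with its usual filtration $(\cF_t)$. We define $X(t)=0$ for $t\le0$ and
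\begin{equation}\label{eq_sde}
dX_i(t)=\sqrt{2a_i(t)}\,dw_i(t),\qquad t\ge0,\quad i=1,\dots,d,
\end{equation}
where the speeds $a_i(t)\in[1,K]$ are chosen by the following rules.
\begin{itemize}
\item Level $k$ is \emph{active} at time $t\ge0$ if $k\le4N$ and $t<R^{8N}\tau_{k-1}$.
\item Level $k$ is \emph{driven} at time $t$ if it is active and $|X(\pi_{k-1}(t))-x|_\infty<\rho_{k-1}$ for some $x\in A_{k-1}$.
\item For a free coordinate, $a_i(t)=1$. For any other coordinate,
\[
a_i(t)=\sa\big(R^kX_i(\pi_k(t))\big),
\]
where $k$ is the largest level driven at time $t$ such that $i\in\cB_k$.
\end{itemize}
Such a level exists: since $0\in A_k$ for every $k$, all sufficiently negative levels are driven at time $t$.
On each interval $[j\tau_{4N},(j+1)\tau_{4N})$ the speeds are constant and are determined by the past. Hence \eqref{eq_sde} defines $X$ step by step.

We say that level $k$ is \emph{overridden} at time $t$ if one of the levels $k+J,k+2J,\dots$ is driven at time $t$.

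\medskip
\noindent\emph{Exceptional events.}
A pair $(k,t)$ is \emph{admissible} if level $k$ is active at time $t$ and $t\ge\tau_{k-1}$. Given $t$, we write
\[
t_k=t-\tau_k,\qquad W_k=[t_k-TR^{-2k},\,t].
\]
Since $TR^{-2k}+3\tau_k\le\tau_{k-1}$, we have $W_k\subset[t_{k-1}+2\tau_k,t]$.
For an admissible pair, level $k$ is active throughout $W_k$. We call it \emph{busy} if it is driven at all times in $W_k$, and \emph{quiet} if it is driven at no time in $W_k$.
Because the sampling is delayed, both events belong to $\cF_{t_{k-1}}$. Define
\begin{align*}
E_k^+&=\{\text{level $k$ is busy and } Z_k(X(t_k))\le\theta+\gamma\},\\
E_k^-&=\{\text{level $k$ is quiet and } Z_k(-X(t_k))\ge\theta-\gamma\}.
\end{align*}
These events belong to $\cF_{t_k}$. Finally, level $k$ is \emph{steady} if $\osc_{[t-3\tau_k,t]}X\le\rho_k/4$. All these notions refer to the given time $t$.

\begin{lemma}\label{lem_read}
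Let $(k,t)$ be admissible, let the levels $k-1$ and $k$ be steady, and let $|x-X(t)|_\infty\le\frac54\rho_k$.
\begin{enumerate}
\item[(1)] If $x\in A_{k-1}$, then level $k$ is busy.
\item[(2)] If level $k$ is busy and $\omega_k(x)\ne1$, then $E_k^+$ occurs.
\item[(3)] If level $k$ is quiet and $\omega_k(x)=-1$, then $E_k^-$ occurs.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in W_k$ we have $\pi_{k-1}(s)\in[t-3\tau_{k-1},t]$. Therefore $|X(\pi_{k-1}(s))-x|_\infty\le\frac14\rho_{k-1}+\frac54\rho_k<\rho_{k-1}$, which proves (1).
Since $|x-X(t_k)|_\infty\le2\rho_k$, (2) and (3) follow from \eqref{eq_lip}.
\end{proof}

\subsection{Key estimates for the controlled diffusion}\label{sec_key}

The following proposition is the core of the construction. It says that a busy level acquires the sign $+1$, and that a quiet level acquires the sign $-1$ almost as rarely as it would under Lebesgue measure.

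\begin{proposition}\label{prop_level}
There is $c_1=c_1(K,I,\ell)>0$ such that, for every admissible pair $(k,t)$,
\begin{equation}\label{eq_P}
\bP(E_k^+\mid\cF_{t_{k-1}})\le e^{-c_1n},\qquad\bP(E_k^-\mid\cF_{t_{k-1}})\le e^{-In}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\eta=\eta(K,I)>0$ be a small number, to be fixed in Step 1. We prove \eqref{eq_P} together with the estimate
\begin{equation}\label{eq_O}
\bE\Big[\int_s^{s+\tau_k}1_{\{\text{level $k$ is overridden at time $t$}\}}\,dt\,\Big|\,\cF_s\Big]\le\eta\tau_k\qquad\text{for all } s\ge0 .
\end{equation}
Step 1 shows that \eqref{eq_O} for a level implies \eqref{eq_P} for the same level.
Step 2 shows that \eqref{eq_P} for all levels $k\ge j+2$ implies \eqref{eq_O} for level $j$.
The required size of $n$ does not depend on the level. Since levels above $4N$ are never active, the proposition follows by downward induction.

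\medskip
\noindent\textbf{Step 1: A level that is rarely overridden.}
Let $(k,t)$ be admissible and assume \eqref{eq_O}. All probabilities in this step are conditional on $\cF_{t_{k-1}}$. Set
\[
Y(r)=R^kX\big(t_k+R^{-2k}(r-T)\big),\qquad r\ge-2/R .
\]
The times involved are not earlier than $t_{k-1}$. We write $a_i(r)$ for the speeds in the new time variable, so that $Y$ satisfies \eqref{eq_sde} with another Wiener process.
Let $O\subset[0,T]$ be the set of times $r$ at which level $k$ is overridden.
The interval $[0,T]$ consists of $TR$ intervals of original length $\tau_k$. Thus \eqref{eq_O} and \eqref{eq_azuma} give
\begin{equation}\label{eq_Osmall}
\bP(|O|>2\eta T)\le e^{-\eta^2TR/2}.
\end{equation}
By \eqref{eq_tail}, outside an event of probability at most $CdR\,e^{-\eta^2R/(64K)}$,
\begin{equation}\label{eq_mod}
|Y(r)-Y(r')|_\infty\le\eta\qquad\text{for } r,r'\in[-2/R,T],\ |r-r'|\le2/R .
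\end{equation}

Suppose that level $k$ is busy. For $i\in\cB_k$ and $r\in[0,T]\setminus O$, we have $a_i(r)=\sa(Y_i(r'))$ with some $r'\in[r-2/R,r]$.
If $|O|\le2\eta T$ and \eqref{eq_mod} holds, then
\[
\int_0^T|a_i(r)-\sa(Y_i(r))|\,dr\le(2K+\sup|\sa'|)T\eta .
\]
Let $v(r,\cdot)=e^{(T-r)\sa D^2}f$. By It\^o's formula,
\[
Z_k(X(t_k))=\frac1n\sum_{i\in\cB_k}\Big(v(0,Y_i(0))+\int_0^T\big(a_i-\sa(Y_i)\big)v_{yy}(r,Y_i)\,dr\Big)+M_T .
\]
Here $M$ is a continuous martingale with $M_0=0$. Since the $Y_i$ are orthogonal, $\langle M\rangle_T\le C/n$.
We take $\eta$ so small that each integral is at most $\gamma$ in absolute value in the situation just described.
Then \eqref{eq_prof1} gives $Z_k(X(t_k))\ge\theta+2\gamma+M_T$, and $E_k^+$ forces $M_T\le-\gamma$. This has probability at most $e^{-cn}$.
Since $R=n^2$, the two exceptional probabilities are much smaller, and the first bound in \eqref{eq_P} follows.

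Suppose now that level $k$ is quiet. For $i\in\cB_k$, let $\bar a_i(r)\in[1,K]$ be the speed prescribed by the largest driven level among $k-J,k-2J,\dots$.
Then $a_i(r)=\bar a_i(r)$ for $r\in[0,T]\setminus O$.
The sampling times of these levels are not later than $t_{k-1}$. Therefore the step functions $\bar a_i$ on $[0,T]$ are $\cF_{t_{k-1}}$-measurable, and we may treat them as deterministic. Put
\[
v_i(r,\cdot)=\exp\Big(\int_r^T\bar a_i(r')\,dr'\;D^2\Big)(K^f).
\]
We have $1\le v_i\le K$ and $K|\partial_{yy}v_i|\le C_2:=K\sup|(K^f)''|$. By It\^o's formula and the orthogonality of the $Y_i$, the process
\[
e^{-C_2n|O\cap[0,r]|}\prod_{i\in\cB_k}v_i(r,-Y_i(r)),\qquad0\le r\le T,
\]
is a supermartingale. At $r=T$ the product equals $K^{nZ_k(-X(t_k))}$. At $r=0$ it is at most $K^{n(\theta-\gamma)}e^{-n(I+2\gamma)}$, by \eqref{eq_prof2}.
We require also that $2C_2T\eta\le\gamma$, and this fixes $\eta$. Markov's inequality and \eqref{eq_Osmall} give
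\[
\bP(E_k^-)\le e^{-n(I+\gamma)}+e^{-\eta^2TR/2}\le e^{-In}.
\]

\noindent\textbf{Step 2: Corrections are rare.}
Assume \eqref{eq_P} for all levels $k\ge j+2$, and fix $s\ge0$. All probabilities in this step are conditional on $\cF_s$.
Put $k_0=j+J-1=j+\ell+1$. Call a time $t\in[s,s+\tau_j]$ \emph{regular} if $t\ge s+3\tau_{j+1}$ and $W_{k_0}$ contains no integer multiple of $\tau_{k_0-1}$.
The other times occupy a fraction at most $C/R$ of the interval. It is thus enough to prove that, at a regular time $t$, level $j$ is overridden with probability at most $\eta/2$.

Let $k^*$ be the largest level active at $t$. We may assume that $k^*\ge j+J$.
Since $t\ge\tau_{j+1}$, we have $k^*\le j+4N+1$, and $(k,t)$ is admissible for $j+2\le k\le k^*$.
By \eqref{eq_tail}, all the levels $j+1,\dots,k^*$ are steady outside an event of probability at most $CdNe^{-cR}$.

Suppose that they are steady and that level $j$ is overridden at time $t$. Then some level in $[j+J,k^*]$ is not quiet. Let $k+1$ be the smallest one.
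It is driven at some time in $W_{k+1}$, and level $k$ is steady. Hence there is a point
\[
x\in A_k\qquad\text{with}\qquad|x-X(t)|_\infty\le\tfrac54\rho_k .
\]
Lemma \ref{lem_read} applies to this point at every level $i$ with $j+2\le i\le k$. There are two cases.

\emph{Case 1: $k=k_0$.} We claim that one of the events $E_{j+2}^+,\dots,E_{k_0}^+,E_{k_0}^-$ occurs.
Suppose that none of the $\ell$ events $E_i^+$ in this list does. By Lemma \ref{lem_read}(1) and (2), $x\in A_{i-1}$ implies $\omega_i(x)=1$ for $j+2\le i\le k_0$.
Lemma \ref{lem_comb}(2) gives $\Sigma_{k_0}(x)=1$. Since $x\in A_{k_0}$, it follows that $\omega_{k_0}(x)=-1$.
By Lemma \ref{lem_read}(2), level $k_0$ is not busy. As $t$ is regular, $\pi_{k_0-1}$ is constant on $W_{k_0}$, so level $k_0$ is quiet.
Now $E_{k_0}^-$ occurs by Lemma \ref{lem_read}(3).

\emph{Case 2: $k\ge j+J$.} The levels $j+J,\dots,k$ are quiet. In particular $x\notin A_{k-1}$, by Lemma \ref{lem_read}(1).
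By Lemma \ref{lem_comb}(1) and Lemma \ref{lem_read}(3), the events $E_i^-$ occur for all $i$ with
\[
\max\{j+J,\,k-\ell+2\}\le i\le k .
\]
This is always at least one event. For all but at most $\ell$ values of $k$, it is $\ell-1$ consecutive events.
Since $E_i^-\in\cF_{t_i}$ and $t_{i-1}\ge s$, successive conditioning in \eqref{eq_P} bounds the probability of $\ell-1$ such events by $e^{-I(\ell-1)n}$.

Altogether, level $j$ is overridden at time $t$ with probability at most
\[
CdNe^{-cR}+\ell e^{-c_1n}+(\ell+1)e^{-In}+4Ne^{-I(\ell-1)n}.
\]
Since $N\le2e^{I(\ell-2)n}$ and $R=n^2$, this is less than $\eta/2$ for large $n$.
\end{proof}

Next we show that the state is positive at most levels, up to a doubly exponentially small probability. For $t\ge1$, define the integer $m(t)\ge0$ and the set $\cK(t)$ by
\[
R^{m(t)}\le\sqrt t<R^{m(t)+1},\qquad\cK(t)=\{k\in\bZ:\ N<k+m(t)<4N\}.
\]
Put $r_0=R^{-5N}$. Let $\Omega_t$ be the event that
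\[
\#\{k\in\cK(t):\ \Sigma_k(x)\ne1\}\le N/4\qquad\text{whenever } |x-X(t)|<r_0\sqrt t .
\]

\begin{proposition}\label{prop_decode}
For every $t\ge1$, $\bP(\Omega_t^c\mid\cF_{t/2})\le R^{-100N}$.
\end{proposition}

\begin{proof}
Write $\cK=\cK(t)$. For each $k\in\cK$, the pair $(k,t)$ is admissible, $t-3\tau_{k-1}\ge t/2$, and $r_0\sqrt t\le\rho_k$.
Let $N_1$ be the number of $k\in\cK$ for which $E_k^+$ occurs, and let $N_2$ be the number of $k\in\cK$ that are not steady.

Let $|x-X(t)|<r_0\sqrt t$. Suppose that the levels $k-\ell,\dots,k$ belong to $\cK$, that they are steady, and that $E_i^+$ occurs for none of them.
Then $\Sigma_k(x)=1$, by Lemma \ref{lem_read}(1) and (2) and Lemma \ref{lem_comb}(2). Hence
\[
\#\{k\in\cK:\ \Sigma_k(x)\ne1\}\le\ell+(\ell+1)(N_1+N_2).
\]
Thus $\Omega_t$ occurs if both $N_1$ and $N_2$ are at most $N/(16(\ell+1))$.

By \eqref{eq_P} and successive conditioning, $\bE[e^{c_1nN_1}\mid\cF_{t/2}]\le2^{3N}$.

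To estimate $N_2$, let $V_i$ be the oscillation of $X$ on $[t-3\tau_i,t-3\tau_{i+1}]$ for $i\in\cK$, except that for the largest $i\in\cK$ the interval is extended to $t$.
If $k\in\cK$ is not steady, then for some $i\in\cK$ with $i\ge k$,
\[
V_i>2^{k-i}\rho_k/8\ge2^{i-k}\rho_i/8 .
\]
Therefore $N_2\le\sum_{i\in\cK}M_i$, where $M_i$ is the number of integers $p\ge0$ with $V_i>2^p\rho_i/8$. By \eqref{eq_tail},
\[
\bE[e^{nM_i}\mid\cF_{t-3\tau_i}]\le1+\sum_{p\ge0}e^{n(p+1)}\,2d\,e^{-c4^pR}\le2 .
\]
The intervals do not overlap, so $\bE[e^{nN_2}\mid\cF_{t/2}]\le2^{3N}$.

Markov's inequality now gives $\bP(\Omega_t^c\mid\cF_{t/2})\le2^{3N+1}e^{-cnN}$. This is at most $R^{-100N}$, because $\log R=2\log n$.
\end{proof}

We can now define the odd function announced in the introduction. Put
\[
h_0(x)=\frac1N\sum_{k:\ 2N<k+m(\langle x\rangle^2)\le3N}\Sigma_k(x).
\]
Let $h$ be the convolution of $h_0$ with a smooth even probability density supported in $B_{r_0/4}$. Then $h$ is smooth and odd, and $|h|\le1$. Finally, set
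\begin{equation}\label{eq_phi}
\beta=e^{-N},\qquad\phi(x)=\langle x\rangle^\beta h(x).
\end{equation}

\begin{proposition}\label{prop_stop}
For every bounded stopping time $\vartheta\ge1$, we have $\bE\,\phi(X(\vartheta))\ge1/16$.
\end{proposition}

\begin{proof}
Put $\Lambda=R^{N/4}$.

\medskip
\noindent\textbf{Step 1: A fixed time.}
Let $t\ge1$, and suppose that $\Omega_t$ occurs and $\Lambda^{-1}\sqrt t\le|X(t)|\le\Lambda\sqrt t$.
If $|x-X(t)|<r_0\sqrt t$, then $|m(\langle x\rangle^2)-m(t)|\le N/2$. The $N$ levels in the definition of $h_0(x)$ thus belong to $\cK(t)$, and $h_0(x)\ge1/2$. Consequently,
\begin{equation}\label{eq_hpos}
h(x)\ge1/2\qquad\text{for } |x-X(t)|\le r_0\sqrt t/2 .
\end{equation}
Given $\cF_{t/2}$, the free coordinates of $X(t)$ are independent Gaussian variables with variance $t$. There are at least $100$ of them, so
\begin{equation}\label{eq_smallball}
\bP\big(|X(t)|<\Lambda^{-1}\sqrt t\,\big|\,\cF_{t/2}\big)\le\Lambda^{-100}=R^{-25N}.
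\end{equation}

\noindent\textbf{Step 2: A dyadic interval of time.}
Let $F$ be the closed set of all $(t,x)$ with $t\ge1$ and $|x|\le\frac12\Lambda\sqrt t$ such that
\[
h(x)\le\tfrac14\qquad\text{or}\qquad|x|\le\tfrac12\Lambda^{-1}\sqrt t .
\]
For an integer $p\ge0$, let $F_p$ be the event that $(t,X(t))\in F$ for some $t\in[2^p,2^{p+1}]$. We claim that
\begin{equation}\label{eq_hit}
\bP(F_p\mid\cF_{2^{p-1}})\le R^{-N}.
\end{equation}
On $F_p$, let $\sigma$ be the first such time, and put $\delta=2^pr_0^2/(64Kd)$.
By Doob's inequality, with probability at least $1/2$ given $\cF_\sigma$, we have
\[
|X(t)-X(\sigma)|\le2^{p/2}r_0/2\qquad\text{for all } t\in[\sigma,\sigma+\delta].
\]
In this case, for each such $t$, either $\Omega_t$ fails or $|X(t)|<\Lambda^{-1}\sqrt t$.
Indeed, $|X(t)|\le\Lambda\sqrt t$. If neither alternative held, we would have $h(X(\sigma))\ge1/2$ by \eqref{eq_hpos}, and also $|X(\sigma)|>\frac12\Lambda^{-1}\sqrt\sigma$. This contradicts $(\sigma,X(\sigma))\in F$.
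Integrating Proposition \ref{prop_decode} and \eqref{eq_smallball} over $t\in[2^p,2^{p+2}]$, we obtain
\[
\frac\delta2\,\bP(F_p\mid\cF_{2^{p-1}})\le2^{p+2}\big(R^{-100N}+R^{-25N}\big).
\]
Since $r_0^2=R^{-10N}$, this proves \eqref{eq_hit}.

\medskip
\noindent\textbf{Step 3: A stopping time.}
For large $n$ we have $(2\Lambda)^\beta\le2$. Let $t\ge1$ and $y=2|x|/(\Lambda\sqrt t)$.
If $y\le1$ and $(t,x)\notin F$, then $\phi(x)\ge t^{\beta/2}/8$. If $(t,x)\in F$, then $\phi(x)\ge-2t^{\beta/2}$. If $y>1$, then $\phi(x)\ge-2y^2t^{\beta/2}$.
In all cases,
\begin{equation}\label{eq_point}
\phi(x)\ge t^{\beta/2}\Big(\frac18-3\cdot1_F(t,x)-\frac{12|x|^2}{\Lambda^2t}\Big).
\end{equation}
By It\^o's formula, and since $t^{\beta/2-1}$ decreases,
\[
\bE\big[\vartheta^{\beta/2-1}|X(\vartheta)|^2\big]\le2Kd+2Kd\,\bE\int_1^\vartheta t^{\beta/2-1}\,dt\le\frac{4Kd}\beta\,\bE\,\vartheta^{\beta/2}.
\]
Put $q=2^{\beta/2}$. Since $\{\vartheta\ge2^{p-1}\}\in\cF_{2^{p-1}}$, estimate \eqref{eq_hit} gives
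\begin{align*}
\bE\big[\vartheta^{\beta/2}1_F(\vartheta,X(\vartheta))\big]
&\le\sum_{p\ge0}q^{p+1}\,\bP\big(F_p\cap\{\vartheta\ge2^{p-1}\}\big)\\
&\le R^{-N}\,\bE\sum_{p\ge0:\ 2^{p-1}\le\vartheta}q^{p+1}
\le\frac{q^3R^{-N}}{q-1}\,\bE\,\vartheta^{\beta/2}.
\end{align*}
We insert both bounds into \eqref{eq_point} and use $q-1\ge\beta/4$ and $\beta=e^{-N}$. The result is
\[
\bE\,\phi(X(\vartheta))\ge\Big(\frac18-Cd\,e^NR^{-N/2}\Big)\bE\,\vartheta^{\beta/2}\ge\frac1{16}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem \ref{thm_lower} and Theorem \ref{thm_main}}\label{sec_final}

The speeds in \eqref{eq_sde} depend on the past of the process. To replace them by functions of $x$, we use the convex, uniformly elliptic operator
\[
\cP(D^2v)=\max_{a\in[1,K]^d}\sum_{i=1}^da_iD_{ii}v .
\]
We need the following known facts. Let $B$ be a ball, $p\in(d,\infty)$, $F\in L_p(B)$, and $\phi\in C^\infty(\overline B)$.
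The problem $\cP(D^2v)=F$ in $B$, $v=\phi$ on $\partial B$, has a unique solution in $W^2_p(B)$, whose norm is bounded in terms of the data \cite{Win}.
If $F$ is H\"older continuous, then $v\in C^2(B)$ by the estimates of Evans, Krylov, and Caffarelli \cite[Chapters 6 and 8]{CC}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm_lower}}]
Choose $I<\log S$ and $\ell\ge3$ such that $I(\ell-2)/(\ell+2)>\log s$. For large $d$, the construction of Section \ref{sec_control} gives $N\ge s^d$. Thus $\beta=e^{-N}\le\exp(-s^d)$.
Let $\phi$ be the function in \eqref{eq_phi}, put $\varepsilon=10^{-3}$, and choose $\varrho_0\ge1$ such that
\begin{equation}\label{eq_rho0}
\bE\big[(\langle X(1)\rangle+1)1_{\{|X(1)|\ge\varrho_0\}}\big]\le1/32 .
\end{equation}
Fix $\varrho>\varrho_0$.

\medskip
\noindent\textbf{Step 1: A subsolution below $\phi+\varepsilon$.}
Take $\lambda>\varepsilon^{-1}\sup_{B_{2\varrho}}|\cP(D^2\phi)|$. There is $v\in C^2(B_{2\varrho})\cap C(\overline{B_{2\varrho}})$ such that
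\[
\cP(D^2v)=\lambda\min\{(v-\phi)_+,1\}\quad\text{in } B_{2\varrho},\qquad v=\phi\quad\text{on }\partial B_{2\varrho}.
\]
Indeed, insert an arbitrary continuous function in place of $v$ on the right-hand side, and solve the resulting problem.
This defines a map of $C(\overline{B_{2\varrho}})$ into a bounded subset of $W^2_p(B_{2\varrho})$, and the map is continuous in the uniform norm by the ABP estimate.
Schauder's theorem gives a fixed point. It is H\"older continuous, and therefore of class $C^2$ inside.

At an interior maximum of $v-\phi$ we have $\cP(D^2v)\le\cP(D^2\phi)<\lambda\varepsilon$. Hence
\[
v\le\phi+\varepsilon\qquad\text{and}\qquad\cP(D^2v)\ge0\quad\text{in } B_{2\varrho}.
\]

\noindent\textbf{Step 2: The subsolution is positive near the origin.}
Extend $v$ by $\phi$ outside $B_{2\varrho}$. Let $\vartheta$ be the first time $t\ge1$ at which $X(t)$ is not in the bounded open set $\{v<\phi\}$. It is finite almost surely.
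In this set $\cP(D^2v)=0$, so that $\sum_ia_i(t)D_{ii}v(X(t))\le0$ for $1\le t<\vartheta$.
Since $|X(t)|\le|X(1)|+2\varrho$ for $1\le t\le\vartheta$, It\^o's formula, Proposition \ref{prop_stop}, and dominated convergence give
\[
\bE\,v(X(1))\ge\bE\,v(X(\vartheta))\ge\bE\,\phi(X(\vartheta))\ge\frac1{16}.
\]
As $v(x)\le\langle x\rangle+1$, it follows from \eqref{eq_rho0} that $\sup_{B_{\varrho_0}}v\ge1/32$.

\medskip
\noindent\textbf{Step 3: A solution between two barriers.}
On $\overline{B_\varrho}$ define
\[
\underline u(x)=v(x)-3\varepsilon+\varepsilon|x|^2/\varrho^2,\qquad\overline u(x)=-\underline u(-x).
\]
Since $\phi$ is odd, we have $\underline u\le\phi-\varepsilon$ and $\overline u\ge\phi+\varepsilon$.
Moreover, $\underline u\in C^2(\overline{B_\varrho})$ and $\cP(D^2\underline u)>0$. A partition of unity gives a smooth map $a^+\colon\overline{B_\varrho}\to[1,K]^d$ such that
\begin{equation}\label{eq_strict}
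\sum_ia_i^+(x)D_{ii}\underline u(x)>0,\qquad\text{and hence}\qquad\sum_ia_i^+(-x)D_{ii}\overline u(x)<0 .
\end{equation}
Take a smooth $\chi\colon\bR\to[0,1]$ that equals $1$ on $(-\infty,-\varepsilon]$ and $0$ on $[\varepsilon,\infty)$. Put
\[
\tilde a(x,y)=\chi(y-\phi(x))\,a^+(x)+\big(1-\chi(y-\phi(x))\big)\,a^+(-x)\in[1,K]^d .
\]
The quasilinear problem
\[
\sum_i\tilde a_i(x,u)D_{ii}u=0\quad\text{in } B_\varrho,\qquad u=\phi\quad\text{on }\partial B_\varrho,
\]
has a solution $u\in C^\infty(\overline{B_\varrho})$.
To see this, insert a H\"older continuous function in place of $u$ in the coefficients, and solve the linear problem \cite[Theorem 6.14]{GT}.
By the global H\"older estimate \cite[Corollary 9.29]{GT}, all the solutions lie in one closed ball of a H\"older space.
This ball is compact and convex in $C(\overline{B_\varrho})$, and the solution map is continuous on it, by the Schauder estimates and uniqueness.
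A fixed point is smooth by repeated use of \cite[Theorem 6.19]{GT}. We set $a_i(x)=\tilde a_i(x,u(x))$.

Suppose that $\underline u-u$ has a positive maximum. It is attained at an interior point, where $u<\phi-\varepsilon$ and therefore $a=a^+$. This contradicts \eqref{eq_strict}.
Thus $u\ge\underline u$, and in the same way $u\le\overline u$. By Step 2,
\[
\osc_{B_{\varrho_0}}u\ge2\Big(\frac1{32}-3\varepsilon\Big)\ge\frac1{20},
\]
while the maximum principle gives $|u|\le\sup_{\partial B_\varrho}|\phi|\le2\varrho^\beta$.

Finally, suppose that \eqref{eq_holder} holds with an exponent $\alpha'$ and a constant $C'$. After rescaling we get $1/20\le4C'(\varrho_0/\varrho)^{\alpha'}\varrho^\beta$ for all $\varrho>\varrho_0$. Hence $\alpha'\le\beta$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm_main}}]
For large $d$ we have $\|b\|\le\sqrt d/100$. By Theorem \ref{thm_upper}, the three upper limits are at most $S$.

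For the lower limits it suffices to consider $\|b\|=0$, since a larger class of operators has worse constants.
Let $0\le u\le1$ be a solution in $B_1$. One of $u$ and $1-u$ is at least $1/2$ at the origin, and hence at least $1/(2H)$ in $B_{1/2}$. By \eqref{eq_osc}, $\alpha\ge1/(2H)$.

Next, after replacing $u$ by $1-u$ if necessary, we may assume that $E=\{u\ge1/2\}\cap B_{1/2}$ has measure at least $|B_{1/2}|/2$.
The function $v(x)=\int_EG(x,y)\,dy$ satisfies $0\le v\le(1-|x|^2)/(2d)$ and solves $\cL v=0$ in $\{u<1/2\}$.
By the maximum principle, $u\ge v$ in $B_1$. Thus $u\ge g$ in $B_{1/2}$, and \eqref{eq_osc} gives $\alpha\ge g$.

Combining these two inequalities with Theorem \ref{thm_lower}, we obtain
\[
\max\Big\{g,\frac1{2H}\Big\}\le\alpha\le\exp(-s^d)
\]
for every $s\in(1,S)$ and all large $d$. Letting $s\uparrow S$ completes the proof.
\end{proof}

\end{document}
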